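# Talagrand and log-Sobolev inequalities for $\Phi^4_3$ and $P(\Phi)_2$, and ergodicity of $\Phi^4_3$ up to the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Talagrand's quadratic transportation inequality for the path laws of the dynamical $\Phi^4_3$ and $P(\Phi)_2$ models. It holds at every coupling, uniformly in the ultraviolet cutoff, the volume and the initial condition. We prove the log-Sobolev inequality for their invariant measures, for any number of components and without correlation inequalities. We also show that at time 2 the relative entropy is at most a constant times the volume, whatever the initial condition. As a consequence, the scalar $\Phi^4_3$ dynamics on $\mathbb R^3$ has a unique invariant measure and synchronises exponentially fast in the entire high-temperature phase.

## 1. Introduction

### 1.1 Previous results

**Transportation inequalities.** Khoshnevisan and Sarantsev [KS] proved Talagrand's inequality $T_2$ for one-dimensional heat equations with space-time white noise. They asked for concentration inequalities in dimension $d\ge2$, where solutions are distributions. Their one-dimensional results were strengthened in [SZ, LSZ]. For singular equations, Gasteratos and Jacquier [GJ] and Bailleul, Hoshino and Takano [BHT] obtained transportation inequalities with subquadratic costs. These do not give $T_2$.

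**Log-Sobolev inequalities.** Bauerschmidt and Dagallier [BD] proved the log-Sobolev inequality for the scalar $\varphi^4_2$ and $\varphi^4_3$ measures whenever the susceptibility is bounded. Their proof uses an Ising correlation inequality, which is not available for general polynomials or vector fields. The sine-Gordon and sinh-Gordon models are treated in [BB, R, ABBD].

**Ergodicity in infinite volume.** Bauerschmidt, Dagallier and Weber [BDW] proved uniqueness of the invariant measure of $\Phi^4_2$ up to the critical point. A key step is a finite-time entropy bound, whose extension to higher dimensions they pose as a question. For $\Phi^4_3$, Duch, Hairer, Yi and Zhao [DHYZ] proved uniqueness and synchronisation at small coupling. They note that their method does not cover the whole high-temperature phase.

### 1.2 Setting

Let $d\in\{2,3\}$, $n\ge1$, $\varepsilon\in2^{-\mathbb N}$, $L\in\mathbb N$ and $\Lambda=(\varepsilon\mathbb Z/L\mathbb Z)^d$. Write $\int f=\varepsilon^d\sum_{x\in\Lambda}f(x)$, and let $\|\cdot\|$ be the norm of $L^2=L^2(\Lambda;\mathbb R^n)$. Gradients of functionals are taken in $L^2$. With $\Delta$ the lattice Laplacian, let $p_t$ be the kernel of $P_t=e^{t(\Delta-1)}$. Put $G_t=\int_t^\infty p_r\,dr$ and $G=G_0$.

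**Assumption.** $U$ is a polynomial on $\mathbb R^n$ of even degree at least 4. Its top homogeneous part $U_0$ has positive definite Hessian away from the origin. If $d=3$, then $\deg U=4$ and $\deg(U-U_0)\le2$.

This covers all scalar $P(\Phi)_2$ models and the $O(n)$ models $|\varphi|^4$ in dimensions 2 and 3, with mass term of either sign.

Let ${:}U{:}=\exp(-\frac12G(0)\Delta_{\mathbb R^n})U$ and $c_\varepsilon=\int G^3$. Let $B=0$ if $d=2$, and $B_{ab}=\frac16\sum_{ijk}\partial_{aijk}U\,\partial_{bijk}U$ if $d=3$. For $\lambda>0$, the renormalised energy, measure and dynamics are
$$V(\varphi)=\int\Big(\tfrac12\varphi\cdot(1-\Delta)\varphi+\lambda\,{:}U{:}(\varphi)+\tfrac12\lambda^2c_\varepsilon\,\varphi\cdot B\varphi\Big),\qquad \nu\propto e^{-V}d\varphi,\tag{1.1}$$
$$d\varphi_t=-\nabla V(\varphi_t)\,dt+\sqrt2\,d\mathsf W_t,\qquad\varphi_0=\varphi .\tag{1.2}$$
Here $\mathsf W$ is a standard Brownian motion in $L^2$. For fixed $\varepsilon$, the Hessian $\nabla^2V$ is bounded below, so (1.2) is well posed and reversible for $\nu$. This lower bound diverges as $\varepsilon\to0$.

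Let $\mathcal P_t$ be the Markov semigroup and $\mathbf P_\varphi^T$ the law of $(\varphi_t)_{t\le T}$. Write $H$ for relative entropy. The log-Sobolev constant $\gamma(\nu)$ is the largest $\gamma$ such that
$$\operatorname{Ent}_\nu F\le\frac1{2\gamma}\mathcal I(F),\qquad \mathcal I(F)=\int\frac{\|\nabla F\|^2}{F}\,d\nu,$$
for all smooth $F>0$.

**Constants never depend on $\varepsilon$, $L$ or the initial condition**, unless stated otherwise. They may depend on $d$, $n$ and $U$, and in Sections 1 and 2 also on $\lambda$.

### 1.3 New results

Below, $\lambda_0>0$ depends only on $d$, $n$ and $U$.

**Theorem 1 (Talagrand inequality).** For all $\lambda,T>0$ there is $C_T$ such that, for every $\varphi$ and every law $\mathbf Q$ on $C([0,T];L^2)$,
$$\inf\ \mathbb E\sup_{t\le T}\|Y_t-Y'_t\|^2\le C_T\,H(\mathbf Q\,|\,\mathbf P^T_\varphi).\tag{1.3}$$
The infimum is over couplings $(Y,Y')$ of $\mathbf Q$ and $\mathbf P^T_\varphi$. If $\lambda\le\lambda_0$, then for every $T$,
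$$\inf\ \mathbb E\int_0^T\|Y_t-Y_t'\|^2dt\le64\,H(\mathbf Q\,|\,\mathbf P^T_\varphi).$$

**Theorem 2 (log-Sobolev inequality).** For every $\lambda>0$ we have $\gamma(\nu)\ge e^{-CL^d}$. If $\lambda\le\lambda_0$, then $\gamma(\nu)\ge1/8$.

**Theorem 3 (entropy bound and synchronisation).** Let $\lambda>0$.

(a) For all $\varphi,\varphi'$, both $H(\mathcal P_2(\varphi,\cdot)\,|\,\mathcal P_2(\varphi',\cdot))$ and $H(\mathcal P_2(\varphi,\cdot)\,|\,\nu)$ are at most $CL^d$.

(b) Let $n=1$ and $\gamma=\gamma(\nu)$. Solutions driven by the same noise satisfy
$$\mathbb E\sup_{\varphi,\varphi'}|\varphi_t(x)-\varphi'_t(x)|\le C\gamma^{-1/2}e^{-\gamma(t-2)},\qquad t\ge2,\ x\in\Lambda .$$

The scalar $\Phi^4_3$ model is the case $d=3$, $n=1$, $\lambda U(\varphi)=\frac\lambda4\varphi^4+\frac{\mu-1}2\varphi^2$. Its susceptibility and critical point are
$$\chi^{\varepsilon,L}(\mu)=\int\nu\big(\varphi(0)\varphi(x)\big)\,dx,\qquad\mu_c(\lambda)=\inf\Big\{\mu:\sup_L\limsup_{\varepsilon\to0}\chi^{\varepsilon,L}(\mu)<\infty\Big\}.$$
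Let $\Phi(\varphi;t)$ be the continuum dynamics on $\mathbb R^3$, with state space $\mathcal C$. Its construction is recalled in Section 2.4.

**Corollary 4 (the continuum $\Phi^4_3$ model).** Let $\lambda>0$.

(a) For every $\mu$, inequality (1.3) holds for the continuum dynamics, on every torus and on $\mathbb R^3$, with the unweighted $L^2$ norm.

(b) For every $\mu>\mu_c(\lambda)$, the dynamics on $\mathbb R^3$ has exactly one invariant probability measure on $\mathcal C$. There are $C,\gamma>0$ such that for all $\varphi,\varphi'\in\mathcal C$, $f\in C_c^\infty(\mathbb R^3)$ and $t\ge2$,
$$\mathbb E\,|\langle\Phi(\varphi;t)-\Phi(\varphi';t),f\rangle|\le Ce^{-\gamma t}\|f\|_{L^1}.\tag{1.4}$$

The continuum solution is not in $L^2$, but the difference of the coupled paths in (a) is. In particular, (a) gives $T_2$ in every negative Sobolev norm. Theorem 2 passes directly to weak limits of $\nu$, for cylindrical $F$.

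To my knowledge, Theorem 1 is new for all these models, and Theorem 2 is new outside the scalar setting of [BD]. Theorem 3(a) supplies in dimension three the entropy bound asked for in [BDW]. Corollary 4(b) extends the uniqueness theorem of [DHYZ] to the whole high-temperature phase.

### 1.4 The main estimate

Let $J_t$ be the derivative of $\varphi_t$ with respect to $\varphi$. Define
$$a(t)^2=\sup_{\varphi,\ \|f\|=1}\mathbb E\|J_tf\|^2,\qquad a^*(T)^2=\sup_{\varphi,\ \|f\|=1}\mathbb E\sup_{t\le T}\|J_tf\|^2 .$$
The supremum over $f$ is outside the expectation. This is what allows bounds independent of the volume.

**Theorem 5.** For all $\lambda,T>0$:

(i) $a^*(T)\le C_T$.

(ii) If $\lambda\le\lambda_0$, then $a(t)\le2e^{-t/2}$ for all $t$.

(iii) Solutions driven by the same noise satisfy $\mathbb E\|\varphi_1-\varphi_1'\|^2\le CL^d$.

Bounds on the linearised equation were proved for $\Phi^4_2$ on a torus in [KT], and at small coupling in [DHYZ, DG]. Here we need every coupling, the unweighted $L^2$ norm on both sides, and no loss as $t\downarrow0$.

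Section 2 deduces all the results from Theorem 5. Sections 3–6 prove Theorem 5 directly on the lattice, without quoting a solution theory for singular SPDEs. The proof borrows the following ideas:

- sewing in time, from Davie [Da] and Gubinelli and Tindel [GT];
- a maximum principle at a solution-dependent scale, from Moinat and Weber [MoW] (see also [CG]);
- time-dependent weights, from Hairer and Labbé [HL];
- restarting at stopping times, from [CLL, KT, DHYZ].

## 2. Consequences of Theorem 5

In semigroup computations we take $F>0$ smooth and constant outside a compact set. For fixed $\varepsilon$ the computations are justified by the lower bound on $\nabla^2V$, and the inequalities extend by density; see [BGL].

### 2.1 Proof of Theorem 1

Assume that $H=H(\mathbf Q|\mathbf P_\varphi^T)$ is finite. By Girsanov's theorem, as in [DGW] and [KS, Lemma 3.1], the canonical process satisfies under $\mathbf Q$
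$$dY_t=(-\nabla V(Y_t)+b_t)\,dt+\sqrt2\,d\widetilde{\mathsf W}_t,\qquad \mathbb E\int_0^T\|b_t\|^2dt=4H .$$
Here $b$ is adapted and $\widetilde{\mathsf W}$ is a Brownian motion in the canonical filtration.

Let $(Y^s_t)_{t\ge s}$ solve (1.2) with noise $\widetilde{\mathsf W}$, starting from $Y_s$ at time $s$. Let $J^s_t$ be its derivative in the starting point. Then $Y'=Y^0$ has law $\mathbf P^T_\varphi$, and $Y_t^t=Y_t$.

After subtracting $\sqrt2\,\widetilde{\mathsf W}$, all these equations are ordinary differential equations. The nonlinear variation of constants formula gives
$$Y_t-Y_t'=\int_0^t\frac{d}{ds}Y^s_t\,ds=\int_0^tJ^s_tb_s\,ds .$$
Given the past at time $s$, the vector $b_s$ is fixed and $Y^s$ is an unperturbed solution of (1.2). Minkowski's inequality therefore gives
$$\Big(\mathbb E\sup_{t\le T}\|Y_t-Y'_t\|^2\Big)^{1/2}\le a^*(T)\int_0^T(\mathbb E\|b_s\|^2)^{1/2}ds\le a^*(T)\sqrt{4TH}.$$
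In the same way,
$$(\mathbb E\|Y_t-Y'_t\|^2)^{1/2}\le\int_0^ta(t-s)(\mathbb E\|b_s\|^2)^{1/2}ds .$$
If $\lambda\le\lambda_0$, then $\int_0^\infty a\le4$, and Young's convolution inequality gives the second claim. ∎

### 2.2 Proof of Theorem 3

(a) Since $\nabla\mathcal P_tF=\mathbb E[J_t^{\mathsf T}\nabla F(\varphi_t)]$, we have $\|\nabla\mathcal P_tF\|^2\le a(t)^2\,\mathcal P_t\|\nabla F\|^2$.

We use the interpolation argument of [RW]. Put $\psi_s=\varphi'+s(\varphi-\varphi')$ and $F_s=\log\mathcal P_{1-s}F$. Then
$$\frac d{ds}\mathcal P_sF_s(\psi_s)=-\mathcal P_s\|\nabla F_s\|^2(\psi_s)+\langle\varphi-\varphi',\nabla\mathcal P_sF_s(\psi_s)\rangle\le\tfrac14a(s)^2\|\varphi-\varphi'\|^2 .$$
Integrate over $[0,1]$ and use the variational formula for entropy. This gives
$$H(\mathcal P_1(\varphi,\cdot)\,|\,\mathcal P_1(\varphi',\cdot))\le\tfrac14a^*(1)^2\|\varphi-\varphi'\|^2 .$$
By joint convexity of $H$ and Theorem 5(iii),
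$$H(\mathcal P_2(\varphi,\cdot)\,|\,\mathcal P_2(\varphi',\cdot))\le\tfrac14a^*(1)^2\,\mathbb E\|\varphi_1-\varphi_1'\|^2\le CL^d .$$
Averaging $\varphi'$ over $\nu$ and using convexity gives the second bound.

(b) By (a) and the log-Sobolev inequality, $H(\mathcal P_t(\varphi,\cdot)|\nu)\le CL^de^{-2\gamma(t-2)}$.

The log-Sobolev inequality also implies $|\nu'(F)-\nu(F)|\le\operatorname{Lip}(F)\sqrt{2H(\nu'|\nu)/\gamma}$ for Lipschitz $F$ [BGL]. Apply this to $F(\varphi)=L^{-d}\int\varphi$, whose Lipschitz constant is $L^{-d/2}$. The powers of $L$ cancel.

Let $\varphi^{\pm R}_t$ be the solutions started from the constants $\pm R$. Their laws are translation invariant. Hence, uniformly in $R$,
$$\mathbb E[\varphi_t^R(x)-\varphi_t^{-R}(x)]=\mathbb EF(\varphi^R_t)-\mathbb EF(\varphi_t^{-R})\le C\gamma^{-1/2}e^{-\gamma(t-2)} .$$
For $n=1$ the flow preserves order, because the difference of two solutions solves a scalar heat equation with a potential. So $|\varphi_t-\varphi_t'|\le\varphi^R_t-\varphi_t^{-R}$ whenever $|\varphi|,|\varphi'|\le R$. Let $R\to\infty$ and use monotone convergence. ∎

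### 2.3 Proof of Theorem 2

We first show that
$$\mathcal I(\mathcal P_tF)\le a(t)^2\,\mathcal I(F).\tag{2.1}$$
(Related criteria based on variable curvature bounds appear in [CFG].) By Cauchy–Schwarz,
$$\frac{\|\nabla\mathcal P_tF\|^2}{\mathcal P_tF}(\varphi)\le\mathbb E\,\frac{\|J_t^{\mathsf T}\nabla F(\varphi_t)\|^2}{F(\varphi_t)} .$$
Integrate against $\nu$. The stationary path on $[0,t]$ has the same law as its time reversal. The matrix $J_t$ is the time-ordered exponential of the symmetric matrices $-\nabla^2V(\varphi_r)$, so reversing the path transposes it. Therefore
$$\mathcal I(\mathcal P_tF)\le\int\frac{\mathbb E\|J_t\nabla F(\varphi)\|^2}{F(\varphi)}\,\nu(d\varphi),$$
which gives (2.1). Since $\frac d{dt}\operatorname{Ent}_\nu\mathcal P_tF=-\mathcal I(\mathcal P_tF)$, it follows that
$$\operatorname{Ent}_\nu F-\operatorname{Ent}_\nu\mathcal P_tF\le\mathcal I(F)\int_0^ta(s)^2ds .\tag{2.2}$$
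For $\lambda\le\lambda_0$, letting $t\to\infty$ gives $\operatorname{Ent}_\nu F\le4\,\mathcal I(F)$.

For general $\lambda$, combine Theorem 3(a) with the Bretagnolle–Huber inequality $d_{\rm TV}\le1-\frac12e^{-H}$. This gives
$$\sup_{\varphi,\varphi'}d_{\rm TV}\big(\mathcal P_2(\varphi,\cdot),\mathcal P_2(\varphi',\cdot)\big)\le1-\tfrac12e^{-CL^d}.$$
A Markov kernel contracts relative entropy by a factor no larger than this supremum [DLM]. Thus $\operatorname{Ent}_\nu\mathcal P_2F\le(1-\frac12e^{-CL^d})\operatorname{Ent}_\nu F$. Inserting this in (2.2) with $t=2$ completes the proof. ∎

### 2.4 Proof of Corollary 4

We quote three results.

1. For fixed $L$ and smooth initial data, the lattice solutions driven by the cell averages of one white noise converge in probability, as $\varepsilon\to0$, to the $\Phi^4_3$ dynamics $\Phi_L$ on the torus [HM]. This dynamics is global in time [MW] and continuous in the initial condition.

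2. The dynamics $\Phi$ on $\mathbb R^3$ is a Markov process on a polynomially weighted Besov space $\mathcal C$ of regularity just below $-\frac12$, which we take to be separable. It has an invariant measure. If smooth $L$-periodic $\varphi^L$ converge to $\varphi$ in $\mathcal C$, then $\Phi_L(\varphi^L;t)\to\Phi(\varphi;t)$ in probability for every $t>0$. This holds for all couplings and masses [DHYZ, Theorem 1.1 and Section 2.1].

3. If $\chi^{\varepsilon,L}(\mu_1)\le\bar\chi$, then $\gamma(\nu)\ge\bar\gamma(\lambda,\mu_1,\bar\chi)>0$ at $\mu=\mu_1$ [BD, Theorem 1.1]. The same bound holds for all $\mu\ge\mu_1$. Indeed, the criterion in [BD, Section 2] is monotone in the susceptibilities, which decrease in $\mu$.

Different conventions for the counterterms shift $\mu$ by a quantity that converges as $\varepsilon\to0$ and $L\to\infty$. We fix the origin of $\mu$ by (1.1). The remaining vanishing shifts do not matter, because of item 3 and because our constants are locally uniform in $\mu$.

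(b) Choose $\mu_1\in(\mu_c,\mu)$. By item 3 there is $\gamma>0$ such that $\gamma(\nu)\ge\gamma$ for every $L$ and all sufficiently small $\varepsilon$. Theorem 3(b) gives (1.4) on the lattice. Items 1 and 2 and Fatou's lemma give it in the limit.

If $\pi$ and $\pi'$ are invariant, (1.4) yields $|\int e^{i\langle\varphi,f\rangle}d(\pi-\pi')|\le Ce^{-\gamma t}\|f\|_{L^1}$ for all $t\ge2$. Hence $\pi=\pi'$.

(a) Encode a path by the numbers $\langle Y_t,f\rangle$, with $t\in(0,T]$ rational and $f$ in a countable dense set of test functions of $L^2$ norm at most 1. Lattice fields are regarded as piecewise constant functions on one period. On $\mathbb R^{\mathbb N}$, take as cost the supremum of the squared coordinate differences. This cost is lower semicontinuous. It equals $\sup_t\|Y_t-Y_t'\|^2$ for continuous distribution-valued paths.

It remains to check that (1.3) survives a weak limit $\mathbf P_k\to\mathbf P$ on $\mathbb R^{\mathbb N}$. Let $\mathbf Q=F\mathbf P$ with $F$ bounded, continuous and positive. Then $\mathbf Q_k=F\mathbf P_k/\mathbf P_k(F)$ converges to $\mathbf Q$, and $H(\mathbf Q_k|\mathbf P_k)\to H(\mathbf Q|\mathbf P)$. The optimal couplings are tight, so lower semicontinuity gives (1.3) for $\mathbf Q$. A general density is an $L^1$ limit of such $F$ with converging entropies, and the same compactness argument applies. ∎

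The proof of (a) applies equally to any continuum or infinite-volume limit of (1.2).

## 3. Short-time expansion

From now on, implicit constants are also independent of $\lambda$, unless stated otherwise.

### 3.1 The remainder equation

Define $\beta\in(0,1]$ by $\deg U=2+2/\beta$, and put $\zeta=\lambda^{\beta/2}$. Let $Z$ be the stationary solution of $dZ=(\Delta-1)Z\,dt+\sqrt2\,d\mathsf W$, with $Z_0$ independent of $\mathsf W$. Its components are independent, with covariance $G_{|t-t'|}(x-x')$. We write ${:}Z^i{:}$ for any Wick monomial of degree $i$ in these components.

The function $v_t=\zeta(\varphi_t-Z_t)$ solves
$$\partial_tv=(\Delta-1)v-\nabla U_0(v)+\sum_{k=1}^{k_*}N_k(v).\tag{3.1}$$

If $d=2$, take $k_*=1$. Then $N_1$ is a linear combination of terms $\zeta^{1+2/\beta-j}\,{:}Z^i{:}\,v^j$ with $j\le2/\beta$.

If $d=3$, take $k_*=4$ and
$$\begin{aligned}N_1&=-\zeta^3\,{:}\nabla U_0{:}(Z),\\ N_2(v)&=-\zeta^2\,{:}\nabla^2U_0{:}(Z)\,v,\\ N_3(v)&=-\zeta\nabla^2U_0(v)Z-\zeta^5c_\varepsilon BZ-\zeta^3\nabla(U-U_0)(Z+v/\zeta),\\ N_4(v)&=-\zeta^4c_\varepsilon Bv .\end{aligned}$$

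For an interval $I=[s,t]$, solve $\partial_ry=(\Delta-1)y+\sum_k\xi^kN_k(y)$ with $y_s=\psi$, as a formal power series in $\xi$. Write $y_t=\sum_{k\ge0}\xi^k\Psi^k_I(\psi)$. Each $\Psi_I^k$ is a polynomial map, and $\Psi^0_I=P_{t-s}$. If $I$ consists of $I'$ followed by $I''$, uniqueness gives
$$\sum_k\xi^k\Psi^k_I=\Big(\sum_k\xi^k\Psi_{I''}^k\Big)\circ\Big(\sum_k\xi^k\Psi^k_{I'}\Big).\tag{3.2}$$

Put $\mathcal Kg(t)=\int_s^tP_{t-r}g_r\,dr$. Then $\Psi^1=\mathcal KN_1(\Psi^0)$, and for $d=3$,
$$\begin{aligned}\Psi^2&=\mathcal KN_2(\Psi^0),\\ \Psi^3&=\mathcal K[N_3(\Psi^0)+N_2(\Psi^1)],\\ \Psi^4&=\mathcal K[N_4(\Psi^0)+N_2(\Psi^2)+N_3'(\Psi^0)\Psi^1].\end{aligned}\tag{3.3}$$

Fix the exponents
$$\theta=\begin{cases}9/20,&d=3,\\2-\beta/2,&d=2,\end{cases}\qquad\sigma=\beta/3,\qquad\kappa=\sigma/200 .$$
In both dimensions, $k_*\theta<2$, $(k_*+1)\theta\ge9/4$ and $2+\theta\ge9/4$.

### 3.2 Kernels and weights

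Let $|x|$ be the torus distance to $0$, and $\langle x\rangle=1+|x|$. Call a weight $u>0$ *tame* if $\log u$ is $b_0$-Lipschitz. All weights below are built from constants and boundedly many bounded powers of $\langle x\rangle$, $e^{\langle x\rangle}$ and $1+c\langle x\rangle^\kappa$, where $c>0$. We can therefore fix $b_0$, depending only on $\deg U$, so that all of them are tame.

For $0<t\le1$ put $\hat t=\sqrt t\vee\varepsilon$ and $q_t(x)=\hat t^{-d}e^{-b|x|/\hat t}$. The rate $b$ may decrease from line to line, but can be kept as large as we wish. Let $\eta>0$ be small. We use the standard bounds
$$|\nabla^kp_t|\lesssim\hat t^{-k}q_t\quad(k\le3),\qquad\int|x|^2p_t(x)\,dx\lesssim t,$$
$$0\le G_t(x)\lesssim\begin{cases}(\sqrt t+|x|+\varepsilon)^{-1},&d=3,\\(|x|+\varepsilon)^{-\eta},&d=2.\end{cases}$$
Here $\nabla$ is the lattice gradient. The first bound follows by shifting the Fourier contour by $b/\hat t$. The last follows by integration in time and also holds at $t=0$.

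By Cauchy–Schwarz, $\int p_t(x)|x|e^{b|x|/\hat t}dx\lesssim\sqrt t$. Hence, for tame $u$,
$$\|u^{-1}e^{t\Delta}|f|\|_{L^{\mathsf p}}\le(1+C\sqrt t)\,\|u^{-1}f\|_{L^{\mathsf p}},\qquad\mathsf p\in\{2,\infty\}.\tag{3.4}$$
For $t+t'\le1$ we also have
$$q_t*q_{t'}\lesssim q_{t+t'},\qquad q_t(x-z)\,q_{t'}(z-y)\lesssim(t\wedge t')^{-d/2}q_{t+t'}(x-y).\tag{3.5}$$

For $d=3$ put $\Sigma_r=3p_rG_r^2$. Since $\partial_rG_r=-p_r$, we have $c_\varepsilon=\int_0^\infty(\int\Sigma_r)\,dr$. The second renormalisation is contained in the kernel
$$\Gamma_t=\int_0^t\Sigma_r*p_{t-r}\,dr-c_\varepsilon p_t .$$

**Lemma 6.** For $K\in\{p,\Gamma\}$ and $t\le1$, we have $|K_t|+\sqrt t\,|\nabla K_t|\lesssim t^{-\eta}q_t$. Consequently,
$$|K_t(x)-K_t(x')|\lesssim|x-x'|^{2\eta}\,t^{-2\eta}\,(q_t(x)+q_t(x')).\tag{3.6}$$

*Proof.* Only $\Gamma$ needs an argument. We have $\Sigma_r\lesssim(r\wedge1)^{-1}p_r$. Write
$$\Gamma_t=\int_0^{t/2}\Big(\Sigma_r*p_{t-r}-p_t\!\int\!\Sigma_r\Big)dr+\int_{t/2}^t\Sigma_r*p_{t-r}\,dr-p_t\int_{t/2}^\infty\Big(\int\Sigma_r\Big)dr .$$
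For $r\le t/2$,
$$|p_{t-r}(x-y)-p_t(x)|\lesssim(|y|/\sqrt t+r/t)\,e^{b|y|/\hat t}q_t(x).$$
So the first integrand is $\lesssim r^{-1}(r/t)^{1/2}q_t$. The second term is $\lesssim q_t$, and the third is $\lesssim\log(2/t)\,q_t$.

A gradient costs a factor $t^{-1/2}$ in the first and third terms. In the second it costs the integrable factor $(t-r)^{-1/2}$. For (3.6), use the gradient bound when $|x-x'|\le\sqrt t$ and the triangle inequality otherwise. ∎

### 3.3 The stochastic estimate

**Proposition 7.** There is a random variable $\Xi>0$, independent of the choice of initial condition, with
$$\|\Xi\|_{L^{\mathsf p}(\mathbb P)}\le C_{\mathsf p}(\zeta+\zeta^C)\qquad\text{for all }\mathsf p<\infty,$$
such that the following holds.

Let $I\subset[0,1]$ be a dyadic interval, $\ell=|I|^{1/2}$ and $1\le k\le k_*$. Then $\Psi_I^k(\psi)$ is a sum of boundedly many terms $X(\psi,\dots,\psi)$. Each $X$ is $j$-linear for some $j$ with $(j-1)\beta-k\theta\le-\sigma$. For tame $u_1,\dots,u_j$ and $\mathsf p\in\{2,\infty\}$,
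$$\Big\|\frac{X(f_1,\dots,f_j)}{\langle x\rangle^{\kappa\sigma}u_1\cdots u_j}\Big\|_{L^{\mathsf p}}\le\Xi\,\ell^{k\theta}\,\Big\|\frac{f_1}{u_1}\Big\|_{L^{\mathsf p}}\prod_{l\ge2}\Big\|\frac{f_l}{u_l}\Big\|_{L^\infty}.\tag{3.7}$$
Any of the arguments may play the role of $f_1$. For $j=0$, the bound reads $|X|\le\Xi\,\ell^{k\theta}\langle x\rangle^{\kappa\sigma}$.

*Proof.* **Step 1: the terms.** Expand the products in (3.3) by Wick's formula. Double contractions occur only in $N_2(\Psi^1)$ and $N_2(\Psi^2)$.

In the first, the coefficient is $\frac12\cdot\frac16\cdot6\sum_{bij}\partial_{abij}U\,\partial_{bijm}U=3B_{am}$. In the second it is $\frac12\cdot\frac12\cdot2$ times the same sum, which is again $3B_{am}$. Together with the two counterterms, these contractions give
$$\zeta^5B\int_I\Gamma_{t-r}*Z_r\,dr\qquad\text{and}\qquad\zeta^4B\int_I\Gamma_{t-r}*P_{r-s}\psi\,dr .$$

Thus, componentwise and up to a constant times a positive power of $\zeta$, each term has a kernel $X(x;y_1,\dots,y_j)$ of one of two types.

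*Type I*, with $K\in\{p,\Gamma\}$:
$$\int_Idr\int dz\ K_{t-r}(x-z)\,{:}Z^i(r,z){:}\prod_{l=1}^jp_{r-s}(z-y_l).$$

*Type II*, with $e\in\{0,1\}$, $i\le2$ and $i'\le3$:
$$\iint_{s<r'<r<t}dr\,dr'\iint dz\,dz'\ p_{t-r}(x-z)\,(p_{r-r'}G_{r-r'}^e)(z-z')\,{:}Z^i(r,z)Z^{i'}(r',z'){:}\ \Pi .$$
Here $\Pi=1$ if $j=0$. If $j=1$, then $\Pi$ is $p_{r-s}(z-y_1)$ or $p_{r'-s}(z'-y_1)$.

For $d=2$ only type I occurs, and we set $\alpha=2$. For $d=3$, set $\alpha=2-i/2$ in type I and $\alpha=4-e-(i+i')/2$ in type II. The terms that occur for $d=3$ are these.

| $k$ | Type I | Type II | $j$ |
|---|---|---|---|
| 1 | $i=3$ | none | $0$ |
| 2 | $i=2$ | none | $1$ |
| 3 | $i\le1$ | $2e+i+i'=5$ | $\le2$ |
| 4 | $i=0$ | $2e+i+i'\le4$ | $\le1$ |

In all cases $\alpha>k\theta$ and $(j-1)\beta-k\theta\le-\sigma$.

**Step 2: second moments.** Put $\rho(r)=(t-r)\wedge(r-s)$. We use an elementary fact. Suppose $f,\tilde f\ge0$ have integrals at most $\mathsf m$, with $f\le\mathsf m\rho^{-d/2}$ and $\tilde f\le\mathsf m\tilde\rho^{-d/2}$. Then
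$$\iint f(z)\tilde f(\tilde z)\,(|z-\tilde z|+\varepsilon)^{-c}\lesssim\mathsf m^2(\rho\tilde\rho)^{-c/4},\qquad0\le c<d.\tag{3.8}$$
To see this, split at $|z-\tilde z|=\sqrt\rho$, do the same with $\tilde\rho$, and take the geometric mean of the two bounds.

*Type I, except $d=i=3$.* The function $z\mapsto q_{t-r}(x-z)\prod_lq_{r-s}(z-y_l)$ varies by a bounded factor over distances $\sqrt{\rho(r)}$. If $\mathsf m_r(x;y)$ is its integral, its supremum is therefore $\lesssim\mathsf m_r\rho(r)^{-d/2}$. Lemma 6, (3.8) and Minkowski's inequality in $r$ give
$$\|X(x;y)\|_{L^2(\mathbb P)}\lesssim\int_I\rho(r)^{\alpha/2-1-C\eta}\,\mathsf m_r(x;y)\,dr.\tag{3.9}$$

*Type II.* Symmetrisation decreases the norm of a Wiener chaos kernel. So, up to a constant, the second moment is bounded by the contribution of the single pairing
$$G_{|r-\tilde r|}(z-\tilde z)^i\,G_{|r'-\tilde r'|}(z'-\tilde z')^{i'} .$$
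In these factors use $G_r(z)\lesssim r^{-1/4}(|z|+\varepsilon)^{-1/2}$. Also use $G_{r-r'}^e\lesssim(r-r')^{-e/2}$, and replace each $p$ by $q$.

Let $\mathsf m=1$ if $j=0$, and $\mathsf m=q_{t-s}(x-y_1)$ if $j=1$. By (3.5), the product of the kernels $q$ defines a measure in $(z,z')$ of mass $\lesssim\mathsf m$. Its two marginal densities are $\lesssim\mathsf m\rho(r)^{-3/2}$ and $\lesssim\mathsf m\rho(r')^{-3/2}$. When $\Pi$ is attached to $z$, the second marginal is the first convolved with $q_{r-r'}$, and we use $\rho(r')\le\rho(r)+r-r'$.

Apply Hölder's inequality and then (3.8) with $c=(i+i')/2\le5/2$. This gives
$$\mathbb E\,X(x;y)^2\lesssim\mathsf m^2\int_{I^4}\frac{g(r,r')\,g(\tilde r,\tilde r')}{|r-\tilde r|^{i/4}\,|r'-\tilde r'|^{i'/4}},\qquad g(r,r')=|r-r'|^{-e/2}\rho(r)^{-i/8}\rho(r')^{-i'/8}.$$
For $I=[0,1]$ the integral is finite by Young's inequality. Indeed, the convolution kernel is in $L^{5/4}$ because $i,i'\le3$. Also $g\in L^{5/3}$, because the three singular exponents of $g^{5/3}$ are each below 1 and have sum below 2. This remains true after multiplying $g$ by $\rho(r)^{-2\eta}$. By scaling,
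$$\|X(x;y)\|_{L^2(\mathbb P)}\lesssim\ell^{\alpha}\,\mathsf m .\tag{3.10}$$
The remaining type I term, with $d=i=3$ and $j=0$, is the same computation without the primed variables.

Now let $|x-x'|\lesssim\ell$, and use (3.6) for the outermost kernel. The same computations bound $X(x;y)-X(x';y)$, with an extra factor $|x-x'|^{2\eta}\ell^{-C\eta}$ and with the majorants at $x$ and $x'$ added.

**Step 3: suprema.** Let $\bar q$ be $q_{t-s}$ with the fixed rate $2b_0+1$. For a function $Y(y_1,\dots,y_j)$ define
$$[Y]_x^2=\int\frac{dy_1}{\bar q(x-y_1)}\Big(\int|Y|\prod_{l\ge2}e^{b_0|x-y_l|}dy_l\Big)^2 .$$
For $j=0$ use the absolute value. These norms are uniformly equivalent as $x$ ranges over a cube of side $\ell$. By (3.5),
$$\int\mathsf m_r(x;y)\prod_{l\ge2}e^{b_0|x-y_l|}dy_l\lesssim\bar q(x-y_1).$$
Combine (3.9), (3.10), Gaussian hypercontractivity and Minkowski's inequality. For $x,x'$ in such a cube and every $2\le\mathsf p<\infty$,
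$$\big\|[X(x;\cdot)]_x\big\|_{L^{\mathsf p}(\mathbb P)}\lesssim\ell^{\alpha-C\eta},\qquad\big\|[X(x;\cdot)-X(x';\cdot)]_x\big\|_{L^{\mathsf p}(\mathbb P)}\lesssim|x-x'|^{2\eta}\ell^{\alpha-C\eta}.$$
By Kolmogorov's chaining argument, the first bound also holds for the supremum over the cube.

Choose $\eta$ so small that $\alpha-C\eta\ge k\theta+\eta$. There are $O(\ell^{-2-d})$ pairs of an interval and a cube per unit volume. For large $\mathsf p$, summing over these pairs gives
$$\mathbb E\sup_{I,x}\Big(\frac{[X(x;\cdot)]_x}{\ell^{k\theta}\langle x\rangle^{\kappa\sigma}}\Big)^{\mathsf p}\lesssim\sum_{\ell^2\in2^{-\mathbb N_0}}\ell^{\eta\mathsf p-2-d}\sum_{y\in\mathbb Z^d}\langle y\rangle^{-\kappa\sigma\mathsf p}<\infty .$$

Finally, suppose $|f_l|\le u_l$ for $l\ge2$. Cauchy–Schwarz gives
$$|X(f_1,\dots,f_j)(x)|\le[X(x;\cdot)]_x\,(\bar q*|f_1|^2)^{1/2}(x)\prod_{l\ge2}u_l(x).$$
The map $f\mapsto(\bar q*|f|^2)^{1/2}$ is bounded on $L^2$ and $L^\infty$ with any tame weight. The scalar kernels are symmetric in $y_1,\dots,y_j$. So (3.7) holds with $\Xi$ a constant times the sum of the above suprema, each multiplied by its power of $\zeta$. ∎

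## 4. A sewing lemma

Let $A_t=\nabla^2U_0(v_t)\ge0$ and $D_t=J_tf$. The contributions of $\sum_kN_k$ to the Duhamel formulas for $v$ and $D$ are
$$E_{ts}=v_t-P_{t-s}v_s+\int_s^tP_{t-r}\nabla U_0(v_r)\,dr,\qquad E'_{ts}=D_t-P_{t-s}D_s+\int_s^tP_{t-r}A_rD_r\,dr .$$
The next lemma shows that they are small on the natural time scale of a large solution.

**Lemma 8.** Let $M\ge1$ and $m(x)=M\langle x\rangle^\kappa$. Assume that $\delta:=\Xi M^{-\sigma}\le1$, and that $|v_r|\le m^\beta$ for all $r\in[s_0,t_0]\subset[0,1]$. Let $W=e^{c\langle x\rangle}$ with $0\le c\le2$.

For $s_0\le s<t\le t_0$ put $\omega=\sqrt{t-s}\,m$ and $\varpi=\omega^\theta+\omega^{9/4}$. Then
$$|E_{ts}|\lesssim\delta^{1/9}m^\beta\varpi,\qquad\|\varpi^{-1}WE'_{ts}\|\lesssim\delta^{1/9}\sup_{r\in[s_0,t_0]}\|WD_r\| .$$

*Proof.* Normalise the supremum on the right to 1. To treat both bounds together, introduce a symbol $\iota$ with $\iota^2=0$. A polynomial map extends by $F(v+\iota D)=F(v)+\iota F'(v)D$. Then $\mathbf v=v+\iota D$ solves (3.1).

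For $\mathbf f=f+\iota f'$ and a weight $u$, put
$$|\mathbf f|_u=\|f/(m^\beta u)\|_{L^\infty}+\|Wf'/u\| .$$
Write $\mathbf f=O(u)$ if $|\mathbf f|_u\lesssim1$. Thus $\mathbf v_r=O(1)$ and $\nabla U_0(\mathbf v_r)=O(m^2)$.

Since $m^{(j-1)\beta-k\theta}\langle x\rangle^{\kappa\sigma}\le M^{-\sigma}$, Proposition 7 gives, for every term $X$ of $\Psi_I^k$,
$$|X(\mathbf f_1,\dots,\mathbf f_j)|_{\omega^{k\theta}u_1\cdots u_j}\lesssim\delta\prod_l|\mathbf f_l|_{u_l}.\tag{4.1}$$

For dyadic $I=[s,t]\subset[s_0,t_0]$ define
$$F_I=-\int_IP_{t-r}\nabla U_0(\mathbf v_r)\,dr,\qquad\mathcal G_I=F_I+\sum_{k=0}^{k_*}\Psi^k_I,\qquad R_I=\mathbf v_t-\mathcal G_I(\mathbf v_s).$$
We have $F_I=O(\omega^2)$. By (4.1), both $\mathcal G_I(\mathbf v_s)$ and $R_I$ are $O((1+\omega)^2)$.

**Step 1: $R_I=O(\omega^{9/4})$.** Let $R_*=\sup_I|R_I|_{\omega^{9/4}}$, where $\omega$ is the weight belonging to $I$. For fixed $\varepsilon$, $L$ and sample path, (3.1) is an ordinary differential equation, and $\mathcal G_I$ contains its full first Picard iterate. So $|R_I|$ is at most a path-dependent constant times $|I|^2$. Hence $R_*<\infty$.

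Split $I$ at its midpoint $r$ into $I'$ and $I''$. Then
$$R_I=R_{I''}+\big[\mathcal G_{I''}(\mathbf v_r)-\mathcal G_{I''}(\mathbf v_r-R_{I'})\big]+\big[\mathcal G_{I''}(\mathcal G_{I'}(\mathbf v_s))-\mathcal G_I(\mathbf v_s)\big].$$

In the first bracket, both arguments are $O((1+\omega)^2)$. By multilinearity and (4.1), this bracket equals
$$P_{t-r}R_{I'}+R_*\,O\big(\omega^{9/4+\theta}(1+\omega)^C\big).$$

In the second bracket, $F_I$ cancels $F_{I''}+P_{t-r}F_{I'}$. Removing $F_{I'}$ from the arguments of $\Psi^k_{I''}$, for $k\ge1$, costs $O(\omega^{2+\theta}(1+\omega)^C)$. What remains is the value at $\xi=1$ of the polynomial
$$\Big(\sum_{k\le k_*}\xi^k\Psi^k_{I''}\Big)\Big(\sum_{k\le k_*}\xi^k\Psi_{I'}^k(\mathbf v_s)\Big)-\sum_{k\le k_*}\xi^k\Psi^k_I(\mathbf v_s).$$
Its coefficients of order at most $k_*$ vanish by (3.2). Its coefficient of order $k$ is $O(\omega^{k\theta})$ by (4.1). So the second bracket is $O(\omega^{9/4}(1+\omega)^C)$.

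Fix $\omega_0\in(0,1)$. If the set $\{x:\omega(x)\le\omega_0\}$ is nonempty, then $\sqrt{|I|}\le\omega_0$. The weight belonging to $I'$ and $I''$ is $\omega/\sqrt2$. Using (3.4), we obtain
$$|\mathbf 1_{\omega\le\omega_0}R_I|_{\omega^{9/4}}\le\big(2^{-9/8}(2+C\omega_0)+C\omega_0^\theta\big)R_*+C .$$
On the complement, $R_I=O((1+\omega)^2)$ gives $|\mathbf 1_{\omega>\omega_0}R_I|_{\omega^{9/4}}\le C\omega_0^{-9/4}$. Since $2^{-1/8}<1$, a small fixed $\omega_0$ yields $R_*\lesssim1$.

**Step 2: smallness.** Let $\mathbf E=E+\iota E'$. For dyadic $I$ we have $\mathbf E_{ts}=R_I+\sum_{k=1}^{k_*}\Psi_I^k(\mathbf v_s)$. Hence
$$\mathbf E_{ts}=O(\omega^{9/4}+\delta\omega^\theta).\tag{4.2}$$
Also $\mathbf E_{ts}=\mathbf E_{tr}+P_{t-r}\mathbf E_{rs}$. Every interval is, up to its endpoints, a union of nonoverlapping dyadic intervals with at most two of each length. Summing geometric series extends (4.2) to all intervals.

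Now cut $[s,t]$ into $N$ equal parts and apply (4.2) to each. This gives
$$\mathbf E_{ts}=O(N^{-1/8}\omega^{9/4}+N\delta\,\omega^\theta).$$
Take $N=\lceil\delta^{-8/9}\rceil$. ∎

## 5. Pathwise bounds

For $0<T\le1$ put $\Xi_T=\Xi\,T^{\sigma/4}$.

**Proposition 9 (coming down from infinity).** For every initial condition and all $0<t\le T$,
$$|v_t(x)|^{1/\beta}\le C\,(1+\Xi_T^{1/\sigma})\,t^{-1/2}\langle x\rangle^\kappa .$$

*Proof.* Let $\Theta$ be the maximum of $t^{1/2}\langle x\rangle^{-\kappa}|v_t(x)|^{1/\beta}$ over $[0,T]\times\Lambda$, attained at $(t,x)$. It suffices to reach a contradiction when $\Theta$ is large and $\Xi_T\Theta^{-\sigma}$ is small.

Put $m_0=|v_t(x)|^{1/\beta}$, $h=m_0^{-2}\le t\Theta^{-2}$ and $s=t-h$. Lemma 8 applies on $[s,t]$ with $M=\Theta s^{-1/2}$. Here $\delta\le\Xi_T\Theta^{-\sigma}$ and $m(x)\le(1+C/\Theta)m_0$. For $r\in[s,t]$, it bounds $|E_{rs}|$ by a tame weight whose value at $x$ is $\lesssim\delta^{1/9}m_0^\beta$.

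The function $w_r=v_r-E_{rs}$ solves $\partial_rw=(\Delta-1)w-\nabla U_0(w+E_{rs})$, with $w_s=v_s$. Homogeneity and positivity of $U_0$, together with Young's inequality, give
$$(\partial_r-\Delta)|w|^2\le-c|w|^{2+2/\beta}+C|E_{rs}|^{2+2/\beta}.$$
Let $y_0=m_0^{2\beta}/2$. For $y\ge0$,
$$y^{1+1/\beta}\ge y_0^{1/\beta}(y-y_0)=2^{-1/\beta}h^{-1}(y-y_0).$$
So, with a fixed $c'>0$,
$$(\partial_r-\Delta+c'/h)(|w|^2-y_0)\le C|E_{rs}|^{2+2/\beta}.$$
Apply Duhamel's formula on $[s,t]$ at the point $x$. Use (3.4) with $\sqrt h\le1/\Theta$, and divide by $m_0^{2\beta}$. We obtain
$$(1-C\delta^{1/9})^2-\tfrac12\le e^{-c'}\big(\tfrac12+C/\Theta\big)+C\delta^{1/9}.$$
This is false when $\Theta$ is large and $\delta$ is small. ∎

Let $S_{ts}$ be the solution operator of $\partial_ty=(\Delta-1-A_t)y$. Since $A\ge0$, the Trotter product formula gives
$$|S_{ts}f|\le P_{t-s}|f|.\tag{5.1}$$
This use of convexity is essential, because the bound $|A_t|\lesssim1/t$ is not integrable at $t=0$.

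**Proposition 10.** There is $\delta_0\in(0,1]$ such that, if $\Xi_T\le\delta_0$, then for every initial condition and every $f$,
$$\sup_{t\le T}\|e^{\langle x\rangle}(J_t-S_{t0})f\|\lesssim\Xi_T^{1/9}\,\|e^{2\langle x\rangle}f\| .$$

*Proof.* Put $W_t=e^{(2-t)\langle x\rangle}$ and $D_*=\sup_{t\le T}\|W_tD_t\|$, which is finite.

First let $0<s<t\le2s\wedge T$. By Proposition 9, Lemma 8 applies on $[s,t]$ with $M=Cs^{-1/2}$, $\delta\le\Xi s^{\sigma/2}$ and $W=W_t$. On subintervals of $[s,t]$ we have $\varpi\lesssim((t-s)/s)^{\sigma/18}\langle x\rangle^{3\kappa}$. Therefore
$$\|\langle x\rangle^{-3\kappa}W_tE'_{rs}\|\lesssim\Xi^{1/9}(t-s)^{\sigma/18}D_*,\qquad s\le r\le t .$$
The function $y_r=D_r-E'_{rs}$ solves $\partial_ry=(\Delta-1-A_r)y-A_rE'_{rs}$. Thus
$$D_t-S_{ts}D_s=E'_{ts}-\int_s^tS_{tr}A_rE'_{rs}\,dr .$$
Since $|A_r|\lesssim s^{-1}\langle x\rangle^{2\kappa}$, (5.1) and (3.4) give
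$$\|\langle x\rangle^{-5\kappa}W_t(D_t-S_{ts}D_s)\|\lesssim\Xi^{1/9}(t-s)^{\sigma/18}D_* .\tag{5.2}$$

Now fix any $t\le T$. Put $t_k=2^{k-1}t$ for $k\le0$, and $t_k=(1-2^{-k-1})t$ for $k\ge0$. Then $t_{k+1}\le2t_k$. The length $h_k=t_{k+1}-t_k$ satisfies $h_k\le t-t_{k+1}$ and $h_k\le2^{-|k|}T$. Telescoping gives
$$D_t-S_{t0}f=\sum_{k\in\mathbb Z}S_{t,t_{k+1}}\big(D_{t_{k+1}}-S_{t_{k+1},t_k}D_{t_k}\big).$$
The decrease of $W$ in time pays for the polynomial weight in (5.2):
$$W_t\le e^{-h_k\langle x\rangle}W_{t_{k+1}}\lesssim h_k^{-5\kappa}\langle x\rangle^{-5\kappa}W_{t_{k+1}} .$$
Since $\sigma/18-5\kappa\ge\sigma/36$, we get
$$\|W_t(D_t-S_{t0}f)\|\lesssim\Xi^{1/9}D_*\sum_kh_k^{\sigma/36}\lesssim\Xi_T^{1/9}D_* .$$
Also $\|W_tS_{t0}f\|\lesssim\|W_0f\|$. For small $\delta_0$ it follows that $D_*\lesssim\|W_0f\|$. Inserting this in the last display proves the claim. ∎

## 6. Proof of Theorem 5

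**(iii)** We have $\varphi_1-\varphi'_1=(v_1-v_1')/\zeta$. Propositions 7 and 9 give $\mathbb E|\varphi_1(0)-\varphi_1'(0)|^2\le C_\lambda$ for all initial conditions. By translation invariance, the same holds at every $x$. Integrate over $\Lambda$.

**(i)** For $y\in(\mathbb Z/L\mathbb Z)^d$, let $\mathbf 1_y$ be the indicator of the unit cube $y+[0,1)^d$. For $T\le1$ put
$$k(y)=\sup_{\varphi,\ \|f\|\le1}\Big(\mathbb E\sup_{t\le T}\|\mathbf 1_yJ_t\mathbf 1_0f\|^2\Big)^{1/2}.$$
For fixed $\varepsilon$ this is finite, because $\nabla^2V$ is bounded below. By translation invariance and the inequalities of Minkowski and Young,
$$\mathbb E\sup_{t\le T}\|J_tf\|^2\le\sum_y\Big(\sum_zk(y-z)\|\mathbf 1_zf\|\Big)^2\le\|k\|_{\ell^1}^2\|f\|^2.\tag{6.1}$$

To bound $k$, let $f=\mathbf 1_0f$ with $\|f\|\le1$. By (5.1) and Proposition 10, there is $C_1$, independent of $T$ and $\lambda$, with two properties:

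- $\|e^{\langle x\rangle}S_{t0}f\|<C_1$ for all $t\le1$;
- $\sup_{t\le T}\|e^{\langle x\rangle}J_tf\|<C_1$ on the event $\{\Xi_T\le\delta_0\}$.

Let $\tau$ be the first time at which $\|e^{\langle x\rangle}J_tf\|$ reaches $C_1$. It is a stopping time, and
$$\mathbb P(\tau\le T)\le\pi:=\mathbb P(\Xi_T>\delta_0)\lesssim(\zeta+\zeta^C)\,T^{\sigma/4}.$$
For $t\le\tau$ we have $\|\mathbf 1_yJ_tf\|\le g(y):=Ce^{-|y|}$.

On $\{\tau\le T\}$, decompose $J_\tau f=\sum_z\mathbf 1_zJ_\tau f$ and restart the equation from $\varphi_\tau$. The strong Markov property and the definition of $k$ give
$$\Big(\mathbb E\,\mathbf 1_{\tau\le T}\sup_{\tau\le t\le T}\|\mathbf 1_yJ_tf\|^2\Big)^{1/2}\le\sqrt\pi\,(k*g)(y).\tag{6.2}$$
Hence $k\le g+\sqrt\pi\,k*g$. If $\sqrt\pi\,\|g\|_{\ell^1}\le\frac12$, then
$$\|k\|_{\ell^1}\le2\|g\|_{\ell^1}\le C.\tag{6.3}$$
For each $\lambda$ this condition holds for some $T=T(\lambda)>0$. Then (6.1) bounds $a^*(T)$. The Markov property gives $a^*(T+T')^2\le a^*(T)^2(1+a^*(T')^2)$, which extends the bound to all times.

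**(ii)** For small $\lambda$, (6.3) holds with $T=1$. Take $\delta_1\le\delta_0$ and let $\pi_1=\mathbb P(\Xi>\delta_1)$. With $f$ as above and $t\le1$, use Proposition 10 on $\{\Xi\le\delta_1\}$. On the complement, use (6.2) and the bounds by $g$. This gives
$$\big(\mathbb E\|\mathbf 1_y(J_t-S_{t0})f\|^2\big)^{1/2}\le\big(C\delta_1^{1/9}+2\sqrt{\pi_1}\big)g(y)+\sqrt{\pi_1}\,(k*g)(y).$$
Choose first $\delta_1$ and then $\lambda_0$ so that the sum of the right side over $y$ is at most $1/5$ for $\lambda\le\lambda_0$.

The pair $(J,S)$ is translation covariant in law. The argument for (6.1) therefore gives $(\mathbb E\|(J_t-S_{t0})f\|^2)^{1/2}\le\|f\|/5$ for every $f$. By (5.1),
$$a(t)\le e^{-t}+\tfrac15,\qquad t\le1 .$$
In particular $a(1)\le e^{-1/2}$. The Markov property gives $a(t+t')\le a(t)a(t')$. Hence $a(t)\le\frac65e^{-\lfloor t\rfloor/2}\le2e^{-t/2}$. ∎
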